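# Humbert surfaces of large discriminant: general type, minimal models and hyperbolicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Humbert surface $\mathcal H_D$ is of general type for every discriminant $D>64^2$, square or not. For $D>324^2$ it satisfies the Green–Griffiths–Lang conjecture, and its rational and elliptic curves are Hirzebruch–Zagier curves. We determine the minimal model of $\mathcal H_{N^2}$ for all $N\ge65$ prime to $6$. This settles Frengley's minimal model conjecture, which needs a correction when $5\mid N$. We also obtain an explicit geometric Frey–Mazur theorem.

## 1. Introduction

### Previous results

We work over $\mathbb C$. Let $Z_{N,r}$ be the compactified moduli surface of triples $(E,E',\phi)$, where $\phi:E[N]\cong E'[N]$ raises the Weil pairing to the power $r$. Let $Z^{\rm sym}_{N,r}$ be its quotient by $\tau(E,E',\phi)=(E',E,r\phi^{-1})$. The Humbert surface $\mathcal H_{N^2}$ is birational to $Z^{\rm sym}_{N,-1}$.

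Frengley [F] determined the Enriques–Kodaira type of every $Z^{\rm sym}_{N,r}$. In particular, $\mathcal H_{N^2}$ is of general type exactly when $N\ge22$ and $N\ne24$. Hermann had treated prime $N$, and Hirzebruch, Hausmann and Bassendowski had treated fundamental discriminants $D\equiv1\pmod4$ (see [F, §1]). I know of no result for arbitrary $D$. Frengley also constructs smooth models $Z^\circ_{N,r}$ of $Z_{N,r}$ and $W^{\rm small}_{N,r}$ of $Z^{\rm sym}_{N,r}$. He conjectures that both are minimal for large $N$ prime to $6$ [F, Conjecture 11.11].

Bakker and Tsimerman [BT] proved that, for large primes $p$, all curves of bounded gonality on $Z_{p,r}$ are Hecke curves. They deduced Hermann's minimality conjecture for $Z_{p,r}$ for large $p$. The appendix to [CS] extends their Frey–Mazur theorem to composite level. The constants in these results are not explicit. The preprint [S] proves a Frey–Mazur theorem for semistable curves, also in positive characteristic. Rousseau and Touzet [RT] proved the Green–Griffiths–Lang conjecture for all but finitely many Hilbert modular surfaces; that theorem does not cover the symmetric quotients.

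### New results

Let $L$ be an even lattice of signature $(2,2)$, with quadratic form $Q(x)=(x,x)/2$, dual $L'$ and determinant $D=|L'/L|$. Let $\mathbb D\cong\mathbb H^2$ be a component of
$$\{[w]\in\mathbb P(L_{\mathbb C}):(w,w)=0,\ (w,\bar w)<0\}.$$
Let $\Gamma_L$ be the group of isometries preserving $\mathbb D$ and acting trivially on $L'/L$, and let $\Gamma^1_L$ be its subgroup of determinant $1$. Put
$$W_L=\Gamma_L\backslash\mathbb D,\qquad Z_L=\Gamma_L^1\backslash\mathbb D.$$
Every $\mathcal H_D$ is birational to some $W_L$ of determinant $D$ (§2). The surfaces $Z^{\rm sym}_{N,r}$ and $Z_{N,r}$ compactify some $W_L$ and $Z_L$ with $D=N^2$ (§6).

A positive rational line $\ell$ defines a disc $\mathbb D_\ell=\mathbb D\cap\ell^\perp$. Its image is a *special* (Hirzebruch–Zagier) curve. Its *level* is the integer $m=\frac12|\det(L\cap\ell^\perp)|$. Degrees of curves are taken with respect to the Hodge bundle.

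**Theorem A.** *Let $X=W_L$ with $D>4096$, or $X=Z_L$ with $D>16\pi^4\approx1558.5$. Then $X$ is of general type. Every curve of $X$ contracted by the birational map to the minimal model is special, of level $m\le\min(256,\lceil\sqrt D\,\rceil)$.*

**Theorem B.** *Let $N$ be prime to $6$, and let $\rho(N,r)$ be the number of square roots of $r$ modulo $N$.*

1. *If $N\ge41$, then $Z^\circ_{N,r}$ is minimal.*
2. *If $N\ge65$ and $5\nmid N$, then $W^{\rm small}_{N,r}$ is minimal.*
3. *If $N\ge65$ and $5\mid N$, the minimal model of $W^{\rm small}_{N,r}$ is obtained by contracting exactly $\rho(N,r)$ disjoint $(-1)$-curves, each an image of $X_1(5)$.*

So for $N\ge65$, Frengley's conjectured minimality holds unless $5\mid N$ and $r$ is a square, and in that case it fails. For example, it fails for $\mathcal H_{65^2}$. In cases 2 and 3 the plurigenera are
$$P_n=\tbinom n2\big(K_{\rm small}^2+\mathbf 1_{5\mid N}\,\rho(N,r)\big)+1+p_g\qquad(n\ge2),$$
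with $p_g$ and $K^2_{\rm small}$ given by [F, Theorem 9.7, Lemma 11.6].

**Theorem C.** *Assume one of the following, so that $\epsilon<1$:*

- *$X=W_L$, $D>324^2$ and $\epsilon=2/((D/16)^{1/8}-1)$;*
- *$X=Z_L$, $D>(4\pi)^4$ and $\epsilon=4\pi D^{-1/4}$.*

*Then every non-special irreducible curve $C\subset X$ of geometric genus $g$ satisfies*
$$2g-2\ge(1-\epsilon)\deg C.$$
*Only finitely many curves in $X$ have genus at most $1$, and all are special. Every nonconstant entire curve in the Baily–Borel compactification $\overline X$ that meets $X$ lies in the closure of one of them.*

**Corollary D.**

1. *Let $E,E'$ be elliptic curves over the function field of a complex curve of genus $g$, not both isotrivial and not geometrically isogenous. If $E[N]\cong E'[N]$, then $N\le16\pi^2(2g-1)^2$.*
2. *If $N>324$ is prime, the curves of genus at most $1$ on $Z^{\rm sym}_{N,r}$ are exactly the Hecke curves $X_0^+(m)$ of genus at most $1$, with $mr$ a nonzero square modulo $N$.*

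I do not treat discriminants below these bounds. When $\gcd(N,6)>1$, Theorem A restricts the exceptional curves, but I do not list them.

### Method

We construct a function $\Psi\ge0$ such that $e^{-\Psi}$ behaves like the squared norm of a modular form of weight at most $2$. It vanishes to high order at all cusps and fixed points, and its divisor consists of special curves.

The summands of $\Psi$ are Kudla's Green functions [K]. The Poisson identity relating them is the one behind the modularity theorem of [HZ], used with positivity in the spirit of [CE]. Twisting the invariant metric by a form of low weight is a standard device (see [RT]). The idea of comparing a curve's degree with its incidence at cusps and fixed points comes from [BT].

## 2. Lattices

Write $\delta=\sqrt D$, and write $\det M$ for the absolute value of a Gram determinant. A *root* is a vector of $L$ with $Q=1$; its reflection lies in $\Gamma_L$. We assume $D>16$, so $\Gamma_L$ acts faithfully. Elements of determinant $1$ act on $\mathbb H^2$ through $\mathrm{SL}_2(\mathbb R)^2$, and the others exchange the factors.

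For $z=[w]$, let $V_-$ be the plane spanned by $\operatorname{Re}w$ and $\operatorname{Im}w$, and let $V_+=V_-^\perp$. The tangent space at $z$ is $\operatorname{Hom}(\mathbb Cw,V_+\otimes\mathbb C)$. Put $\|w\|^2=-(w,\bar w)$, $dd^c=\frac i{2\pi}\partial\bar\partial$, and
$$\Omega=-dd^c\log\|w\|^2=\frac1{4\pi}\Big(\frac{dx_1dy_1}{y_1^2}+\frac{dx_2dy_2}{y_2^2}\Big).$$
Then $\deg C=\int_C\Omega$.

The next lemma holds in any rank and signature.

**Lemma 1.** *Let $V\subset L_{\mathbb Q}$ be nondegenerate and $M=L\cap V$. Then $\det(L'\cap V^\perp)=\det M/D$. If an isometry $\gamma$ of $L$ is trivial on $L'/L$ and on $V^\perp$, then $\det M$ divides $\det(1-\gamma|V)$.*

*Proof.* Orthogonal projection maps $L'$ onto $M'$ with kernel $L'\cap V^\perp$. This gives the first claim. The second follows from $(1-\gamma)M'=(1-\gamma)L'\subset M$. ∎

In particular, if $\ell$ has level $m$, a generator $x$ of $L'\cap\ell$ has $Q(x)=m/D$.

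**Humbert surfaces.** The threefold $\mathcal A_2$ is the modular variety of $\Lambda=U^2\oplus\langle2\rangle$, where $U$ is the hyperbolic plane. The surface $\mathcal H_D$ is the image of $x^\perp$ for a primitive $x\in\Lambda'$ with $Q(x)=D/4$ [vdG, Ch. IX]. By Lemma 1, $L=\Lambda\cap x^\perp$ has determinant $D$. An isometry of $\Lambda$ fixing $x$ is trivial on $\Lambda'/\Lambda=\mathbb Z/2$. It is therefore trivial on $L'/L$, because $L'$ is the projection of $\Lambda'$. Conversely, elements of $\Gamma_L$ extend by the identity on $x$. So $\mathcal H_D$ is birational to $W_L$.

**Lemma 2.** *Let $\gamma\in\Gamma_L$ have order $\nu>1$ and fix $z$. Then one of the following holds.*

1. *$\det\gamma=1$, $\gamma|V_+=1$, $\nu\le3$, and $L'\cap V_+$ has rank $2$ and determinant at most $4/D$.*
2. *$\det\gamma=1$, $\gamma|V_-=1$, $\nu\le3$, and $L\cap V_+\cong A_1^2$ or $A_2$.*
3. *$\gamma$ is the reflection in a root lying in $V_+$.*
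4. *$\det\gamma=-1$, $\gamma|V_-\ne1$, $\nu\le6$, and $V_+$ contains a line of level at most $4$.*

*Proof.* Since $|\det(1-\gamma)|\le16<D$, Lemma 1 shows that $1$ is an eigenvalue.

If $\det\gamma=1$, then $\gamma$ rotates both planes. So it is trivial on one of them, and both are rational. On the other plane, $\det(1-\gamma)=4,3,2,1$ for $\nu=2,3,4,6$ respectively. The only positive definite even binary lattices of determinant at most $4$ are $A_2$ and $A_1^2$. Lemma 1 gives case 1 or 2.

If $\det\gamma=-1$, then $\gamma$ reflects $V_+$ and rotates $V_-$ with integral trace, so $\nu\le6$. If the rotation is trivial, apply Lemma 1 to the $(-1)$-eigenline. Otherwise the fixed space is a line $\ell\subset V_+$, and $0<\det(1-\gamma|\ell^\perp)\le8$. ∎

Hence $\gamma$ fixes a curve pointwise only if $\pm\gamma$ is a reflection. So the branch locus of $\mathbb D\to X$ consists of finitely many points and special curves. Call its complement $X_0$.

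**Cusps.** We recall some standard facts. Let $u\in L$ be primitive isotropic, with $(u,L)=h\mathbb Z$. The lattice $K=(L\cap u^\perp)/\mathbb Zu$ has determinant $d^2$, where $d=\delta/h$. Its dual is $K'=(L'\cap u^\perp)/\mathbb Z(u/h)$.

Normalising $(w,u)=1$ identifies $\mathbb D$ with $K_{\mathbb R}+i\mathcal C$, where $\mathcal C$ is a component of $\{Q<0\}$. In these coordinates $\|w\|^2=4|Q(\operatorname{Im}z)|$. For $x\in u^\perp$ with image $\bar x\in K_{\mathbb R}$, the function $(x,w)$ equals $(\bar x,z)$ plus a real constant.

Translation by $v\in K_{\mathbb Q}$ is the Eichler transformation
$$E(u,v):x\mapsto x+(x,u)v-(x,v)u-Q(v)(x,u)u.$$
Every rational unipotent isometry has this form. It lies in $\Gamma_L$ exactly when $v\in K$; for necessity, apply it to $x\in L'$ with $(x,u)=1$.

## 3. The function $\Psi$

Put $R(x,z)=2|(x,w)|^2/\|w\|^2$. The form $Q+sR$ is positive definite for $s\ge1$. Kudla's Green function is
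$$\xi(x,z)=\int_1^\infty e^{-2\pi(Q(x)+sR(x,z))}\,\frac{ds}s .$$
Fix $t>0$, and set $\kappa=t^2/\delta$ and $k=1+\kappa$. Define the $\Gamma_L$-invariant function
$$\Psi(z)=\sum_{0\ne x\in L}\xi(x/\sqrt t,z)+\kappa\sum_{0\ne x\in L'}\xi(\sqrt t\,x,z)\in(0,\infty].$$
For a positive definite subspace $V$, put
$$a(V)=\sum_{0\ne x\in L\cap V}e^{-2\pi Q(x)/t}+\kappa\sum_{0\ne x\in L'\cap V}e^{-2\pi tQ(x)}.$$

**Proposition 3.**

1. *Let $f$ be a holomorphic map from a connected manifold to $\mathbb D$ whose image lies in no $x^\perp$ with $0\ne x\in L_{\mathbb R}$. Then the series for $\Psi\circ f$ converges in $L^1_{\rm loc}$.*
2. *For a local holomorphic choice of $w$, the function $\Phi=-\Psi-k\log\|w\|^2$ is plurisubharmonic, and*
$$dd^c\Phi=k\Omega-dd^c\Psi=\sum_\ell a(\ell)[\mathbb D_\ell].$$

*Proof.* We have $\xi\le e^{-2\pi(Q+R)}\log(1+1/(2\pi R))$. As $x$ runs over a Euclidean unit sphere, the functions $(x,w\circ f)$ form a compact family of nonzero holomorphic functions. So the functions $\log R(x,f)$ are bounded in $L^1_{\rm loc}$. The Gaussian factor then gives (1).

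For (2), the Poincaré–Lelong formula gives
$$dd^c\xi(x)=\varphi(x)-e^{-2\pi Q(x)}[x^\perp],$$
with $\varphi(x)$ smooth. At a given point, choose $w$ so that its derivative $\dot w$ along a given tangent vector lies in $V_+\otimes\mathbb C$. Direct differentiation shows that the Hermitian form of $\varphi(x)$ has the value
$$\|w\|^{-2}\big(4\pi|(x,\dot w)|^2-(\dot w,\bar{\dot w})\big)e^{-2\pi(Q+R)(x)}.$$
This formula extends to $x=0$, with $\varphi(0)=-\Omega$.

Split $\dot w$ into real and imaginary parts. The expression becomes a combination of functions $(4\pi x_1^2-1)e^{-\pi|x|^2}$, where $|x|^2=2(Q+R)$ and $x_1$ is a unit linear coordinate. Hence the Fourier transform in $x$ satisfies $\hat\varphi=-\varphi$. Poisson summation gives
$$\sum_{x\in L}\varphi(x/\sqrt t)+\kappa\sum_{x\in L'}\varphi(\sqrt t\,x)=0.$$
The terms with $x\ne0$ therefore sum to $k\Omega$, locally uniformly. With (1), this proves the identity of currents.

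Finally, $\Phi$ is the decreasing limit of its partial sums. These are quasi-plurisubharmonic, with $dd^c\ge-o(1)\Omega$ locally. So $\Phi$ is plurisubharmonic. ∎

## 4. Growth at fixed points and cusps

From now on the parameters satisfy
$$\begin{aligned}X=W_L:&\quad 8\le t\le\sqrt\delta,&c&=\sqrt{t/2}-1;\\ X=Z_L:&\quad2\pi\le t\le\sqrt\delta,&c&=t/2\pi.\end{aligned}$$
In both cases $\kappa\le1$, $c\le t/2\pi$ and $2c\le t/2-1$. Let $\Gamma$ be the group defining $X$.

Poisson summation gives, for a positive definite form $P$ on a lattice $M$ of rank $j$,
$$\sum_{x\in M}e^{-2\pi\alpha P(x)}\ge\alpha^{-j/2}(\det P)^{-1/2}.\tag{1}$$
In particular, if $X=W_L$ and $\ell$ has level at most $4$, then
$$a(\ell)\ge\kappa\big(\delta/\sqrt{8t}-1\big)\ge(t/2)^{3/2}-1\ge5c.\tag{2}$$

At a cusp $u$, put $\Phi^*(y)=\sup_{\operatorname{Im}z=y}\Phi(z)$. Since $\Phi$ is plurisubharmonic and $K$-periodic, $\Phi^*$ is finite and convex on $\mathcal C$.

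**Lemma 4.** *For $y_0\in\mathcal C$, $0\ne v\in K\cap\overline{\mathcal C}$ and $T\ge0$,*
$$\Phi^*(y_0+Tv)\le\Phi^*(y_0)-2tT.$$

*Proof.* We may take $v$ primitive. Put $y=y_0+Tv$ and $n=-Q(v)$. By convexity, it suffices to prove $\Psi\ge2tT-o(T)$ uniformly on $\operatorname{Im}z=y$.

Let $x_0$ generate $K'\cap v^\perp$. If $n>0$, then $Q(x_0)=n/d^2$ by Lemma 1. If $n=0$, then $x_0=\pm v/d$. Let $M_1\subset L$ be spanned by $u$ and a lift of $v$. Let $M_2\subset L'$ be spanned by $u/h$ and a lift of $x_0$.

On the lattice spanned by $u$ and a lift of $x\in K_{\mathbb R}$, the form $Q+sR$ has Gram determinant
$$\frac s{|Q(y)|}\Big(2Q(x)+\frac{s\,(x,y)^2}{|Q(y)|}\Big),$$
independently of $\operatorname{Re}z$. As $T\to\infty$, the determinants on $M_1$ and $M_2$ are therefore asymptotic to
$$\frac{2s(2s-1)}{T^2},\ \ \frac{2s}{DT^2}\quad(n>0),\qquad\qquad\frac{s^2}{T^2},\ \ \frac{s^2}{DT^2}\quad(n=0).$$

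Keep only $M_1$ in the first sum defining $\Psi$, and only $M_2$ in the second. Truncate the integrals at $s=s_0$ and apply (1). Omitting the zero vectors costs $O(\log s_0)$. Let $T\to\infty$ and then $s_0\to\infty$. For $n>0$ we obtain
$$\liminf\frac\Psi{tT}\ge\int_1^\infty\Big(\frac1{\sqrt{2s(2s-1)}}+\frac1{\sqrt{2s}}\Big)\frac{ds}s=(2-\sqrt2)+\sqrt2=2.$$
For $n=0$ the lower bound is $\int_1^\infty2s^{-2}ds=2$. ∎

**Proposition 5.** *Let $f:\mathbb H\to\mathbb D$ be holomorphic with $f(\zeta+1)=\gamma f(\zeta)$, where $\gamma\in\Gamma$ has order $\nu\le\infty$. Put $q=e^{2\pi i\zeta}$. Then*
$$\lambda:=\liminf_{q\to0}\frac{\Psi(f(\zeta))}{\log|q|^{-2}}\ge c\Big(1-\frac1\nu\Big).$$

*Proof.* Write $T=\operatorname{Im}\zeta$, so that $\log|q|^{-2}=4\pi T$. The case $\nu=1$ is trivial.

*Finite order.* The map $f$ extends holomorphically in $q^{1/\nu}$, and its value $z$ at $0$ is fixed by $\gamma$. For $x\in V_+$ we have $R(x,f)=O(|q|^{2/\nu})$. Hence $\lambda\ge a(V_+)/\nu$, and we need $a(V_+)\ge(\nu-1)c$.

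In cases 1 and 2 of Lemma 2, inequality (1) gives $a(V_+)\ge t/2-1\ge2c$. In case 3 it gives $a(V_+)\ge\sqrt{t/2}-1=c$. In case 4, use (2).

*Infinite order, determinant $1$.* By the Schwarz lemma, neither component of $\gamma$ is hyperbolic. So its eigenvalues $\alpha_1^{\pm1}\alpha_2^{\pm1}$ have modulus $1$, and one of them equals $1$, as in Lemma 2. Some component is parabolic, so all eigenvalues equal $1$. Thus $\gamma=E(u,v)$ with $0\ne v\in K$.

Exponentiating each coordinate of $f$ and removing the singularity gives
$$f(\zeta)=\zeta v+f_0(q),$$
with $f_0$ holomorphic at $0$. Here $v\in\overline{\mathcal C}$, and $\operatorname{Im}f_0(0)+T_0v\in\mathcal C$ for large $T_0$. Lemma 4 now shows:
$$\text{if $v$ is a sum of $j$ nonzero vectors of $K\cap\overline{\mathcal C}$, then }\ \Psi(f(\zeta))\ge2jtT-O(\log T).\tag{3}$$
Taking $j=1$ gives $\lambda\ge t/2\pi\ge c$.

*Infinite order, determinant $-1$.* Now $\gamma^2=E(u,v)$. Its two components are conjugate, so $Q(v)<0$. The line $\mathbb Qu$ is the image of $(\gamma^2-1)^2$. Hence $\gamma u=\pm u$, and $\gamma v=\pm v$ in $K$ with the same sign.

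Suppose $\gamma u=u$. Then $\sigma=\gamma|K$ is a reflection acting trivially on $K'/K$. By Lemma 1 it is the reflection in some $\rho\in K$ with $Q(\rho)=1$. Lift $\rho$ to a root of $L$, with reflection $s_\rho$. Then $\gamma s_\rho=E(u,v_1)$ for some $v_1\in K$, and $v=v_1+\sigma v_1$.

Adding multiples of $\rho$ to $v_1$ preserves the last equation, so we may assume $(v_1,\rho)\in\{0,1\}$. Then
$$Q(v_1)=\tfrac14\big(Q(v)+(v_1,\rho)^2\big)<\tfrac14.$$
So the integer $Q(v_1)$ is at most $0$. Also $(v_1,v)=Q(v)<0$. Therefore $v_1$ and $\sigma v_1$ lie in $\overline{\mathcal C}$. Applying (3) with $j=2$ to $f(2\zeta)$ gives $\lambda\ge t/2\pi\ge c$.

Suppose $\gamma u=-u$. Then $\gamma$ has eigenvalues $1,-1,-1,-1$. Its fixed line $\ell$ is positive and orthogonal to $u$ and $v$. By Lemma 1, it has level at most $4$. For $x\in\ell$, the function $(x,w(f(\zeta)))$ is bounded as $T\to\infty$, because $(x,v)=0$. It changes sign under $\zeta\mapsto\zeta+1$, because we normalise $(w,u)=1$. So it is $O(|q|^{1/2})$. By (2), $\lambda\ge a(\ell)/2\ge c$. ∎

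## 5. Proofs of Theorems A and C

Let $\Delta$ be the unit disc. Consider a holomorphic map $\Delta^*\times\Delta^j\to X_0$, with $j=0$ or $1$, first coordinate $q$, and monodromy of order $\nu$. Then
$$\text{the density of the pullback of }\Omega^{j+1}\text{ is }O(|q|^{-2(1-1/\nu)}).\tag{4}$$
For finite $\nu$, this holds because the lift extends holomorphically in $q^{1/\nu}$. For $\nu=\infty$, it follows from the Schwarz lemma in each variable.

### Proof of Theorem A

Take $t=8$ for $W_L$ and $t=2\pi$ for $Z_L$. Then $c=1$ and $k<2$.

**General type.** Let $S$ be any smooth projective model of $X$. On a Zariski open set shared with $X_0$, write $e^{-\Psi}\Omega^2=e^\psi\,dV$ in local coordinates. By Proposition 3,
$$dd^c\psi=2\Omega-dd^c\Psi\ge(2-k)\Omega .$$

Near a general point of an omitted curve $\{q=0\}$, Proposition 5 and (4) give $\psi\le o(\log|q|^{-1})$ on each transversal disc. The maximum principle on these discs bounds $\psi$ from above, uniformly. So $\psi$ extends plurisubharmonically across the omitted curves, and then across the remaining points.

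Thus $K_S$ has a singular metric with positive curvature current, dominating a Kähler form on an open set. By [B, Theorem 1.2], the volume of a line bundle is at least $\int\Theta_{\rm ac}^2$ for any closed positive current $\Theta$ in its class. So $K_S$ is big. We have also shown that $e^{-\Psi}\Omega^2$ is a bounded volume form on $S$.

**Contracted curves.** Take $S$ minimal, and let $C\subset X$ be contracted. The Jacobian of $\mathbb D\dashrightarrow S$ vanishes along a lift of $C$. It vanishes to order at least $3$ if $\mathbb D\to X$ is branched along $C$. Pull back the bounded volume form and apply Proposition 3(2). The lift must be some $\mathbb D_\ell$ with $a(\ell)\ge1$, and $a(\ell)\ge3$ in the branched case.

Let $m$ be the level of $\ell$, and let $n$ be the value of $Q$ on a generator of $L\cap\ell$. Put $A(y)=\sum_{j\ne0}e^{-\pi yj^2}$ and $y=2tm/D$. Then
$$a(\ell)=A(2n/t)+\kappa A(y).$$
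The generators of $L\cap\ell$ and $L'\cap\ell$ pair to a nonzero integer. So $4nm/D\ge1$, that is, $2n/t\ge1/y$.

If $X=W_L$ and $n=1$, we are in the branched case, but $a(\ell)\le A(1/4)+A(4)<3$. In all other cases $2n/t\ge1/\pi$. We have
$$A(1/\pi)<0.78,\qquad A(1)<0.09,\qquad A(0.3)<0.83.$$
So $a(\ell)<0.87$ if $y\ge1$, and $a(\ell)<0.92$ if $0.3\le y\le1$. Hence $y<0.3$.

In this range $(1+y^{-1/2})A(1/y)<0.0002$. Put $\beta=t/\sqrt m$, so that $\kappa y^{-1/2}=\beta\sqrt{t/2}\le2\beta$. The identity $1+A(y)=y^{-1/2}(1+A(1/y))$ gives
$$1\le a(\ell)\le2\beta-\kappa+0.0002.$$
Thus $\beta\ge0.4999$, and $m\le256$. If $m\ge\delta+1$, then
$$\kappa\ge\frac{t^2}{m-1}\ge\beta^2+\frac{\beta^4}{64}>\beta^2+0.0009.$$
This would give $1<2\beta-\beta^2$, which is impossible. ∎

### Proof of Theorem C

Take $t=\sqrt\delta$, so that $k=2$ and $\epsilon=k/c$. Let $B$ be a compact Riemann surface or $\mathbb C$. Let $f:B\to\overline X$ be nonconstant, with image contained neither in the boundary nor in the closure of a special curve. Then $B_0=f^{-1}(X_0)$ has discrete complement.

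**The function $\Psi\circ f$ is not identically infinite.** By Proposition 3(1), it suffices to show that a lift of $f|B_0$ lies in no $x^\perp$ with $x\ne0$ real. Suppose it does. The lift has open image in the disc $\mathbb D\cap x^\perp$, so the monodromy group $\Pi$ preserves $\mathbb Rx$. It acts on that disc as a Fuchsian group.

If $\Pi$ is non-elementary, its subgroup fixing $x$ has fixed space exactly $\mathbb Rx$. This line is then rational, contrary to our assumption. If $\Pi$ is elementary, the quotient is a disc, a punctured disc or an annulus. We then obtain a nonconstant bounded holomorphic function on $B_0$, which is impossible.

**Curvature.** Write $e^{-\Psi\circ f/c}f^*\Omega=e^\psi dV$ locally. Each of the two summands $\Omega_i$ of $\Omega$ satisfies $dd^c\log\Omega_i=2\Omega_i$. Hence $dd^c\log f^*\Omega\ge f^*\Omega$, and
$$dd^c\psi\ge(1-\epsilon)f^*\Omega\ge(1-\epsilon)e^\psi dV.$$
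By Proposition 5 and (4), $\psi$ extends subharmonically over $B$. If $B$ is compact of genus $g$, integration gives
$$2g-2\ge(1-\epsilon)\deg f,\qquad\deg f:=\int f^*\Omega.\tag{5}$$
If $B=\mathbb C$, the inequality contradicts the Ahlfors–Schwarz lemma. So every entire curve meeting $X$ lies in a special curve, necessarily of genus at most $1$.

**Finiteness.** A special curve is uniformised by a congruence arithmetic Fuchsian group. Zograf's inequality and the bound $\lambda_1\ge3/16$ show that such a group of genus $g$ has coarea at most $128\pi(g+1)/3$ [LMR]. The degree is the coarea divided by $2\pi$. So special curves of genus at most $1$ have degree at most $128/3$.

The Hodge bundle is ample on $\overline X$, so these curves lie in finitely many algebraic families. If there were infinitely many, curves of genus at most $1$ would cover $X$. This contradicts Theorem A. ∎

## 6. Square discriminant

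Let $\varepsilon=\operatorname{diag}(1,r)$, and equip
$$L=\{A\in M_2(\mathbb Z):rA_{11}+A_{22}\equiv0\bmod N\}$$
with $Q=\det$. Then $L'=M_2(\mathbb Z)+\mathbb Z\varepsilon/N$ and $D=N^2$. For odd $N$, the group $L'/L$ is cyclic, generated by $\varepsilon/N$. Identify $\mathbb D$ with $\mathbb H^2$ so that $A^\perp=\{z_2=Az_1\}$.

An element of $\Gamma^1_L$ preserves $M_2(\mathbb Z)$, so it has the form $A\mapsto\gamma_2A\gamma_1^{-1}$ with $\gamma_i\in\mathrm{SL}_2(\mathbb Z)$. Such a map is trivial on $L'/L$ exactly when $\gamma_2\varepsilon\equiv\varepsilon\gamma_1\pmod N$. For sufficiency, note that if $\gamma_2\varepsilon\gamma_1^{-1}=\varepsilon+NA$, then taking determinants gives $A\in L$.

Thus $\overline{Z_L}=Z_{N,r}$ as defined in [F, §4.1]. Transposition is the reflection in a root and induces $\tau$, so $\overline{W_L}=Z^{\rm sym}_{N,r}$. Special curves parametrise isogenous pairs.

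**Proof of Corollary D(1).** We may assume $N>16\pi^2$. The congruence gives a map $f:B\to Z_{N,r}$ as in the proof of Theorem C. Its monodromy at a pole of $j(E)$ or $j(E')$ is infinite.

Since $\Psi\ge0$, the positive measure $2f^*\Omega-dd^c(\Psi\circ f)$ extends positively over $B$, with total mass $2\deg f$. By Proposition 5 it has an atom of mass at least $c$. Hence $\deg f\ge1/\epsilon$. Now (5) gives $2g-1\ge1/\epsilon=\sqrt N/4\pi$. ∎

For the rest of the paper, $N\ge41$ is prime to $6$.

### 6.1 Frengley's models

Let $\tilde Z$ be the minimal resolution of $Z_{N,r}$. A *Hecke curve* $F_m$ is a component of the locus where $\phi$ is a multiple of a cyclic $m$-isogeny, with $m$ prime to $N$. It has level $m$ and is birational to $X_0(m)$, with $\tau$ acting as the Fricke involution. We use the following facts from [F].

**(F1)** [§4.4] The reduced boundary $D_\infty$ consists of two copies of $X_1(N)$, exchanged by $\tau$, and the chains resolving the points over $(\infty,\infty)$. Let $C_\star$ be the sum of a fibre of $j$ and a fibre of $j'$. Let $E_{3,1}$ be the sum of the interior exceptional $(-3)$-curves. Hermann's formula is
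$$K_{\tilde Z}\equiv\tfrac16C_\star-D_\infty-\tfrac13E_{3,1}.$$

**(F2)** [§4.5, Corollary 6.5, Propositions 6.10 and 6.19, Lemma 8.1] The curves fixed pointwise by $\tau$ are the $F_1$ and the curve $F_w=\{(E,E,\phi):\operatorname{tr}\phi=0\}$. The latter is the image of the discs orthogonal to roots. The boundary chains meeting $F_w$ consist of $(-2)$-curves.

The curves $F_1,\dots,F_4$ are $(-1)$-curves. We have $F_w\cdot F_m=0,1,1,1,2$ for $m=1,\dots,5$. The interior exceptional curves meeting these $F_m$ are listed in the first table of §6.3. Among them, $F_w$ meets only the $(-2)$-curve on $F_1$ and the $(-3)$-curve on $F_3$, once each.

**(F3)** [Constructions 9.1, 9.2 and 11.4] The surface $Z^\circ$ is obtained by contracting all $F_1,\dots,F_4$ and the interior exceptional curves meeting $F_1$ or $F_2$. The quotient $W=Z^\circ/\tau$ is smooth. The surface $W^{\rm small}$ is obtained from $W$ by contracting the images of:

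- the remaining curves over $\tau$-fixed interior singular points;
- the boundary chains meeting $F_w$;
- the $F_m$ with $m\ge5$ whose images are $(-1)$-curves, which include $m=5,6,7,8,9,11$ [Lemma 10.1];
- the interior exceptional curves meeting $F_5$.

**(F4)** [§10.1] The curve $X_0^+(m)$ is not rational for even $m>50$.

### 6.2 Special curves of small level

Call a special curve $F\subset\tilde Z$ *short* if its level $m$ is at most $N$. A generator $x$ of $L'\cap\ell$ then has $Q(x)\le1/N$.

**Lemma 6.** *Let $F$ be short, of geometric genus $g$.*

1. *In $Z_L$, no branch of $F$ meets a different special branch of level at most $25$.*
2. *Each branch of $F$ at an interior singular point is an elliptic point of its normalisation. The exceptional divisor there is a single $(-2)$- or $(-3)$-curve, which the branch meets transversally. If the point is $\tau$-fixed, then $m\le4$.*
3. *Each boundary branch of $F$ meets $D_\infty$ transversally, at a smooth point lying on no other special branch. If $F$ meets a boundary chain consisting of $(-2)$-curves, then $m=N-1$.*
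4. *Each component $E$ of a boundary chain has associated integers $h\mid N$ and $n\ge1$ with $-E^2\ge N/(hn)$. The special branches meeting $E$ at smooth points of $D_\infty$ have levels $j^2h^2n$ with $j\ge1$. There are $h\varphi(j)$ of them for each $j$, where $\varphi$ is Euler's function.*
5. *$F\cdot F_w\le2g+2$, and $F\cdot F_w=0$ if $\tau F\ne F$.*

*Proof.* (1) Suppose two discs of levels $m,m'$ meet. By Lemma 1,
$$4mm'/D^2\ge\det(L'\cap V_+)=\det(L\cap V_-)/D\ge3/D.$$
But $25N<3N^2/4$.

(2) Case 2 of Lemma 2 cannot occur, because nonzero vectors in the duals of $A_1^2$ and $A_2$ have $Q\ge1/4$. In case 1, the stabiliser fixes $x$ and acts on the tangent space by scalars. This gives the first two assertions. If the point is also $\tau$-fixed, its stabiliser in $\Gamma_L$ contains an element of determinant $-1$ that is nontrivial on $V_-$. So a curve of level at most $4$ passes through it, and (1) applies.

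(3), (4) The stabiliser in $\Gamma^1_L$ of a cusp $u$ is the translation group $K$, so the resolution is toric. Its rays are spanned by $v_0,\dots,v_l\in K\cap\overline{\mathcal C}$. Only $v_0$ and $v_l$ are isotropic, and consecutive vectors form bases. For $0<i<l$, the curve $E_i$ satisfies $v_{i-1}+v_{i+1}=-E_i^2\,v_i$.

Put $n_i=-Q(v_i)$. Then
$$-(v_i,v_{i+1})=\sqrt{d^2+4n_in_{i+1}}\ge d=N/h.$$
Pairing the previous relation with $v_i$ gives $-E_i^2\ge d/n_i$.

A special branch at $u$ is given by a primitive vector $x=jx_0+bu/h$. Here $x_0$ lifts a primitive vector of $K'$, $j\ge1$ and $\gcd(b,j)=1$. Let $v\in K\cap\mathcal C$ be the primitive vector orthogonal to $x_0$, and put $n=-Q(v)$. Since $Q(x_0)=n/d^2$, the level is $j^2h^2n$.

The branch is a translate of the one-parameter subgroup $v$. If $v=v_i$, it meets the open orbit of $E_i$ transversally, at a point with coordinate proportional to $\exp(-2\pi ib/jh)$. Otherwise it goes to a node of $D_\infty$. This proves (4).

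The group $K'/K$ is a subquotient of $L'/L$, so it is cyclic. Hence $K$ has a basis of isotropic vectors only if $d=1$, and then $m\ge N^2$. If $d>1$ and $v$ lies strictly between $v_i$ and $v_{i+1}$, then $n\ge n_i+n_{i+1}+d>d$, so $m>N$. Thus a short branch has $v=v_i$ for some $i$.

For a chain of $(-2)$-curves, $v_i=v_0+i\rho$. Cyclicity forces $Q(\rho)=1$ and $l=d$, so $n_i=i(d-i)$. Here $d\ge5$, and $j^2h^2i(d-i)\le hd$ forces $m=N-1$. This proves (3).

(5) By (3), $F$ and $F_w$ do not meet on the boundary. If $\mathbb D_\ell$ meets $\rho^\perp$ for a root $\rho$, then $(x,\rho)^2\le4Q(x)<1$, so $(x,\rho)=0$. Thus $\pm\rho$ is determined by $\ell$ and the point, and its reflection preserves $\mathbb D_\ell$. The two discs are transversal, so at a singular point they separate on $\tilde Z$. Each remaining intersection is transversal and is a fixed point of the nontrivial involution $\tau$ on the normalisation of $F$. There are at most $2g+2$ such points. ∎

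If $5\mid N$, a *$P$-curve* is a special curve of triples $(E,E,\phi)$ with $\phi$ conjugate to
$$\begin{pmatrix}a&b\\0&a\end{pmatrix},\qquad a^2=r,\quad5b=0,\quad b\ne0\quad\text{in }\mathbb Z/N.$$
There are $24\rho(N,r)$ matrices $\phi$ of this kind. Each class under $\mathrm{SL}_2$-conjugacy and sign has $24$ elements. So there are $\rho(N,r)$ such curves. Each has level $25$ and group $\pm\Gamma_1(5)$.

The involution $\tau$ replaces $b$ by $-b$. So does conjugation by a matrix congruent to $\operatorname{diag}(2,3)$ modulo $5$. Hence $\tau$ preserves each $P$-curve. It acts nontrivially on it by (F2).

For any special curve, let $H\subset\mathrm{SL}_2(\mathbb Z)$ be the first projection of the stabiliser of $x$, and let $\mu$ be its index.

**Lemma 7.** *A special curve that is not a Hecke curve has $\mu\ge(p^2-1)/2$ for some prime $p\mid N$. The special curves with $\mu\le12$ are the $P$-curves and the $F_m$ with $m\le9$ or $m=11$.*

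*Proof.* Let $A\in\ell$ be a primitive integer matrix, and put $\theta=\varepsilon^{-1}A\bmod N$. Then
$$H=\{\gamma:A\gamma A^{-1}\in\mathrm{SL}_2(\mathbb Z),\ A\gamma A^{-1}\equiv\varepsilon\gamma\varepsilon^{-1}\bmod N\}.$$
In particular, $H$ commutes with $\theta$. If $\theta$ is scalar, the curve is $F_m$ with $m=\det A$, and $\mu=m\prod_{p\mid m}(1+1/p)$.

Otherwise, for some prime $p$ we can write $\theta=a+p^i\theta_1$, with $p^{i+1}\mid N$ and $\theta_1$ nonscalar modulo $p$. The centraliser of $\theta_1$ in $\mathrm{SL}_2(\mathbb F_p)$ has order $p\pm1$ or $2p$. So $\mu\ge(p^2-1)/2\ge12$.

If $\mu=12$, then $p=5$, and after conjugation $H=\pm\Gamma_1(5)$. Then $A\Gamma(5)A^{-1}\subset\Gamma(5)$, and the Smith normal form shows that $\det A=1$. Finally, $\phi=\theta^{-1}$ commutes with $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\5&1\end{smallmatrix}\right)$. So the curve is a $P$-curve. ∎

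**Proof of Corollary D(2).** The boundary $X_1(N)$ has genus greater than $1$. By §5, a curve of genus at most $1$ is special, of degree at most $128/3$. The stabiliser of $x$ in $\Gamma^1_L$ has index at most $4$ in the stabiliser of $\ell$ in $\Gamma_L$. So a special curve that is not a Hecke curve has degree at least $\mu/24\ge(N^2-1)/48>128/3$. ∎

For short $F$, no element of $\Gamma_L^1$ sends $x$ to $-x$, because $2x\notin L$. So $j$ and $j'$ have degree $\mu$ on $F$. Let $\nu_2,\nu_3,\nu_\infty$ count the elliptic points and cusps of $H$. By (F1), Lemma 6 and the genus formula,
$$K_{\tilde Z}\cdot F=\frac\mu3-\nu_\infty-\frac{\nu_3}3=2g-2+\frac\mu6+\frac{\nu_2}2+\frac{\nu_3}3.\tag{6}$$
By Lemma 6 and (6), a $P$-curve is a smooth rational $(-2)$-curve. It is disjoint from the curves contracted in $Z^\circ$ and is $\tau$-stable. So its image in $W$ is a $(-1)$-curve.

### 6.3 Proof of Theorem B

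Define $W'$ from $W$ by making the contractions in (F3), using only $m\in\{5,6,7,8,9,11\}$, and also contracting the images of the $P$-curves. By Lemma 6, the $P$-curves are disjoint from each other and from all other contracted curves. So $W'$ is smooth.

Let $S=W'$ with $N\ge65$, or $S=Z^\circ$ with $N\ge41$. We show that $S$ is minimal. For the morphism $\pi:\tilde Z\to S$, write
$$K_{\tilde Z}=\pi^*K_S+\mathcal R.$$
The divisor $\mathcal R$ consists of contracted curves, together with $F_w$ (with coefficient $1$) when $S=W'$. Solving $\mathcal R\cdot C=K_{\tilde Z}\cdot C$ for the contracted curves $C$, using (F2), gives the following coefficients.

| Special curve, and interior exceptional curves meeting it | $S=W'$ | $S=Z^\circ$ |
|---|---|---|
| $F_1,\ (-2),\ (-3)$ | $7,4,2$ | $4,2,1$ |
| $F_2,\ (-2)$ | $4,2$ | $2,1$ |
| $F_3,\ (-3)$ | $3,1$ | $1,0$ |
| $F_4$ | $2$ | $1$ |
| $F_5,\ (-2),\ (-2)$ | $2,1,1$ | $0,0,0$ |

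For $S=W'$, the other contracted special curves have coefficient $1$.

Suppose a curve $C\subset\tilde Z$ maps onto a $(-1)$-curve. Then
$$(K_{\tilde Z}-\mathcal R)\cdot C=-\deg(\pi|C)<0.\tag{7}$$
Since $X_1(N)$ is not rational, there are three cases.

**Case 1: $C$ is an interior exceptional curve.** If $S=W'$, then $C$ lies over a point not fixed by $\tau$, so it misses $F_w$. By Lemma 6(1) and (2), $C$ meets at most one branch of a contracted special curve, at an elliptic point. As $C$ is not contracted, that curve can only be $F_7$ when $S=W'$, or $F_3$ when $S=Z^\circ$. In that event $\mathcal R\cdot C=K_{\tilde Z}\cdot C=1$. Otherwise $\mathcal R\cdot C=0\le K_{\tilde Z}\cdot C$. Both contradict (7).

**Case 2: $C$ lies in a boundary chain.** Only contracted special curves contribute to $\mathcal R\cdot C$. For $S=W'$, their levels lie in $\{1,\dots,9,11,25\}$. Lemma 6(4) and $K_{\tilde Z}\cdot C=-C^2-2$ give these bounds.

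| $(h,n)$ | $\mathcal R\cdot C$ at most | $K_{\tilde Z}\cdot C$ at least |
|---|---|---|
| $(1,1)$ | $7+2+2+4=15$ | $63$ |
| $(5,1)$, or $h=1$ and $2\le n\le5$ | $5$ | $11$ |
| $h=1$ and $6\le n\le25$ | $1$ | $1$ |
| all others | $0$ | $0$ |

For $S=Z^\circ$, we have $\mathcal R\cdot C=0$ unless $h=1$ and $n\le4$. In that case $\mathcal R\cdot C\le5<N/4-2$. Again (7) fails.

**Case 3: $C$ comes from a curve of $Z_L$.** By Theorem A, $C$ is short. If $S=W'$, its level is not $N-1$. Indeed, a special curve of level prime to $N$ is a Hecke curve, and $X_0^+(N-1)$ is not rational by (F4).

By Lemma 6, $C$ therefore misses every contracted curve. If $\deg(\pi|C)=1$, then $\mathcal R\cdot C=0$. If $\deg(\pi|C)=2$, then $\mathcal R\cdot C\le2g+2$. In both cases (6) and (7) give
$$\frac\mu6+\frac{\nu_2}2+\frac{\nu_3}3\le\deg(\pi|C).$$

For $S=W'$, this gives $\mu\le12$. By Lemma 7, $C$ has already been contracted. For $S=Z^\circ$, it gives $C=F_m$ with $m\le5$. The case $m=5$ is excluded, since there $\mu=6$ and $\nu_2=2$. So again $C$ has already been contracted.

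Hence $Z^\circ$ and $W'$ are minimal. Since $W'$ is of general type, every $(-1)$-curve of $W$ is contracted in $W'$. So no further values of $m$ occur in (F3), and $W'$ is $W^{\rm small}$ with the images of the $P$-curves contracted. This proves Theorem B. ∎
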